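# Monadically stable classes are structurally nowhere dense

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sparsification conjecture: a class of graphs is monadically stable if and only if it is a first-order transduction of a nowhere dense class. More generally, every monadically stable class of finite relational structures, of any arity, can be encoded in a nowhere dense class of coloured graphs. The encoding is canonical, has almost linear size, and is computable in polynomial time. We also prove the existential positive sparsification conjecture of Mählmann and Siebertz.

## 1. Introduction

Kreutzer and Tazari [KT] asked how the theory of nowhere dense graphs extends to directed and denser classes. They characterised their nowhere crownful classes by a wideness property suited to domination problems. For full first-order logic, the corresponding property is flip-flatness, which characterises the *monadically stable* graph classes [DMST]. A central question about these classes has been whether they are all definable from sparse graphs. We show that they are, for graphs, digraphs and arbitrary relational structures.

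A graph class is **nowhere dense** if for every $r$ there is $t$ such that no member contains, as a subgraph, a subdivision of $K_t$ whose paths have length at most $r$. A **transduction** colours the vertices arbitrarily with finitely many colours, defines new relations by fixed first-order formulas, and takes an induced substructure.

Let $L$ be a finite relational signature. A class $\mathcal C$ of finite $L$-structures is **monadically stable** if no formula $\chi(x,y)$, using $L$ and additional unary predicates, has the following property: for every $t$, some expansion of a member of $\mathcal C$ contains elements $a_1,\dots,a_t,b_1,\dots,b_t$ with $\chi(a_i,b_j)\iff i\le j$. Equivalently, $\mathcal C$ does not transduce all half-graphs.

### Previous results

Every transduction of a nowhere dense class is monadically stable [PZ, AA]. The **sparsification conjecture** (see [O, MS]) asserts the converse for graph classes. It was known for monadically stable classes of bounded shrub-depth [GHNOO], linear clique-width [NORS], clique-width [NOPRS], twin-width [GPT] and, most generally, merge-width [DGP]. In all these cases the sparse class has bounded expansion.

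For general monadically stable graph classes, the best result was that of Braunfeld, Nešetřil, Ossona de Mendez and Siebertz [BNOS]. It gives an encoding in an *almost* nowhere dense class, one whose weak colouring numbers are $n^{o(1)}$. Such a class may contain arbitrarily large cliques.

### New results

**Theorem A.** *Let $\mathcal C$ be a monadically stable class of finite $L$-structures. One can assign to each $M\in\mathcal C$ a graph $H(M)$, vertex-coloured from a fixed finite palette, so that the following hold.*

1. *The class $\{H(M):M\in\mathcal C\}$ is nowhere dense.*
2. *The universe of $M$ is a colour class of $H(M)$. Each relation of $M$ is defined in $H(M)$ by a first-order formula independent of $M$.*
3. *Each colour class of $H(M)$ is a definable set of tuples of $M$ modulo a definable equivalence relation, and the edges are definable in $M$, all by fixed formulas without parameters. In particular, $H(M)$ is computable in polynomial time, and $M\cong M'$ if and only if $H(M)\cong H(M')$.*
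4. *For every $\varepsilon>0$, the graph $H(M)$ has $O_{\mathcal C,\varepsilon}(|M|^{1+\varepsilon})$ vertices and edges, where $|M|$ is the number of elements of $M$.*

Parts 1 and 2 settle the conjecture.

**Corollary B.** *A graph class is monadically stable if and only if it is a transduction of a nowhere dense class.*

A graph class is *co-matching-free* if, for some $t$, no member has $2t$ distinct vertices $a_1,\dots,a_t,b_1,\dots,b_t$ with $a_ib_j$ an edge exactly when $i\ne j$. A graph is *reflexive* if every vertex has a loop. Mählmann and Siebertz [MS] conjectured the next theorem. They proved its "if" direction, and the other direction for bounded merge-width.

**Theorem C.** *A class of reflexive graphs is monadically stable and co-matching-free if and only if it is a transduction, by existential positive formulas, of a nowhere dense class of reflexive graphs.*

Theorem A also transfers algorithms from nowhere dense classes.

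**Corollary D.** *Let $\mathcal C$ be as in Theorem A. An $n$-element $M\in\mathcal C$ can be preprocessed in polynomial time, independently of any query, so that for each fixed first-order formula and each $\varepsilon>0$:*

- *its truth, or its number of solutions, can be computed in time $O(n^{1+\varepsilon})$;*
- *its solutions can be enumerated with constant delay after a further $O(n^{1+\varepsilon})$ steps.*

Model checking was known to be fixed-parameter tractable on monadically stable graph classes [D+], and recently on monadically dependent classes of binary structures [DMT]. Corollary D has no restriction on arity, and it includes counting and enumeration.

### Idea of the proof

In a monadically stable structure, an element can always be added to one side of a forking independence without destroying it. We call any imaginary element with this property a *point*. Examples are the classes of an equivalence relation, and the maximal cliques of a graph made of cliques glued together with large girth.

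The sparse structure consists of the points and the definable unary functions between them. It is easily seen to be nowhere dense. The main work is to show that it loses no information. We do this by "sliding" a definable set along a path of points, using its Cantor–Bendixson rank to measure progress. Compactness then selects a finite part of the structure that works for the whole class.

## 2. Background from stability theory

Fix a monadically stable class $\mathcal C$, and let $T_0$ be the set of sentences true in all its members. A sentence true in some model of $T_0$ is true in some member of $\mathcal C$.

Every completion of $T_0$ is stable. Indeed, an unstable theory has a formula in two single variables, with parameters, that has the order property [Si]. Marking the parameters by unary predicates would contradict monadic stability of $\mathcal C$.

In Sections 2–5 we fix a monster model $\mathbb U$ of a completion of $T_0$ and work in $\mathbb U^{\rm eq}$. Its elements, the *imaginaries*, are classes of tuples under $\emptyset$-definable equivalence relations. Elements of $\mathbb U$ itself are *real*. Each finite tuple of imaginaries is interdefinable with a single imaginary, its *code*.

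Parameter sets are small, and juxtaposition denotes union. A set is **closed** if it is algebraically closed in $\mathbb U^{\rm eq}$. We write $A\perp_C B$ for forking independence and $a\equiv_C a'$ for equality of types over $C$.

We use the following standard facts about stable theories; see [P, Chapter 1] and [Sh, Chapters II–III].

**(F1) Forking calculus.** Independence is invariant and symmetric, and has finite character. It is unaffected by taking algebraic closures. Moreover:

- $A\perp_C BD$ if and only if $A\perp_C B$ and $A\perp_{CB}D$.
- $A\perp_C A$ if and only if $A\subseteq\operatorname{acl}(C)$.
- (Extension.) For all $A,B,C$ there is $A'\equiv_C A$ with $A'\perp_C B$.
- (Local character.) There is no increasing chain $(D_\alpha)_{\alpha<\omega_1}$ with $a\not\perp_{D_\alpha}D_{\alpha+1}$ for all $\alpha$.
- (Dividing.) If $a\not\perp_C b$, then $a$ satisfies a formula $\varphi(x;b,d)$, with $d\in C$, such that $\bigwedge_{j\le k}\varphi(x;b^j,d)$ is inconsistent for some $b^1,\dots,b^k\equiv_C b$.

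**(F2) Stationarity.** If $C$ is closed and $a\perp_C b$, then $\operatorname{tp}(ab/C)$ is determined by $\operatorname{tp}(a/C)$ and $\operatorname{tp}(b/C)$. A *Morley sequence* in $\operatorname{tp}(a/C)$ is an infinite $C$-independent sequence of realisations. It is an indiscernible set over $C$.

**(F3) Finite satisfiability.** If $\operatorname{tp}(a/CB)$ is finitely satisfiable in $C$, then $a\perp_C B$. The converse holds if $C$ is a model.

**(F4) Canonical bases.** For closed $D$, let $\operatorname{cb}(a/D)\subseteq D$ be the algebraic closure of the canonical base of $\operatorname{tp}(a/D)$. For $C\subseteq D$, we have $a\perp_C D$ if and only if $\operatorname{cb}(a/D)\subseteq\operatorname{acl}(C)$. The set $\operatorname{cb}(a/D)$ is unchanged by nonforking extension. It lies in the algebraic closure of any Morley sequence in $\operatorname{tp}(a/D)$.

We record one consequence:
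$$a\perp_D N\ \text{ and }\ a\perp_N\operatorname{cb}(a/D)\quad\Longrightarrow\quad \operatorname{cb}(a/D)\subseteq\operatorname{acl}(N).\tag{1}$$
To see this, put $C=\operatorname{cb}(a/D)=\operatorname{cb}(a/\operatorname{acl}(DN))$. Then $a\perp_{CN}D$, so $a\perp_N D$, and (F4) applies.

**(F5) Local types.** For a formula $\varphi(x;y)$, write $\varphi(a;\mathbb U)=\{b:\ \models\varphi(a;b)\}$. Let $S_\varphi$ be the closure of the family of these sets under pointwise convergence. Thus $X\in S_\varphi$ if and only if, on each finite set, $X$ agrees with some $\varphi(a;\mathbb U)$. This is the space of global $\varphi$-types, and it has finite Cantor–Bendixson rank.

Let $C$ be closed and let $p$ be the global nonforking extension of $\operatorname{tp}(a/C)$. Then $\{b:\varphi(x;b)\in p\}$ is $C$-definable. It is the pointwise limit of $\varphi(a^j;\mathbb U)$ along any Morley sequence $(a^j)$ in $\operatorname{tp}(a/C)$.

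**(F6) Local ranks.** For a finite set $\Delta$ of formulas, the rank $R_\Delta=R(-,\Delta,\aleph_0)$ is finite. The rank $R_\Delta(c/A)$ is the least rank of a formula in $\operatorname{tp}(c/A)$. If $c\not\perp_A B$, then $R_\Delta(c/AB)<R_\Delta(c/A)$ for some $\Delta$. If $R_\Delta(\theta(z;\bar w_0))\le n$, then some formula in $\operatorname{tp}(\bar w_0)$ forces $R_\Delta(\theta(z;\bar w))\le n$.

## 3. Points

**Definition.** A set $X\subseteq\mathbb U^{\rm eq}$ is **indivisible** if, for all $A,B,C$,
$$A\perp_C B\quad\Longrightarrow\quad AX\perp_C B\ \text{ or }\ A\perp_C BX.$$
Otherwise it is *divisible*. A tuple is indivisible if its set of entries is. A **point** is an imaginary $e$ such that $\{e\}$ is indivisible.

The first lemma goes back to Baldwin and Shelah [BS]; compare the f.s. dichotomy in [BL]. We include a proof because our hypothesis concerns a class of finite structures.

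**Lemma 1.** *Every real element is a point.*

*Proof.* Suppose that the real element $c$ is not a point. By finite character there are imaginaries $\alpha\perp_C\beta$ with $\alpha c\not\perp_C\beta$ and $\alpha\not\perp_C\beta c$. These three statements remain true over a small model $N$ with $C\subseteq N^{\rm eq}$ and $N\perp_C\alpha\beta c$. By extension, choose real tuples $\bar a,\bar b$ representing $\alpha,\beta$ with $\bar a\perp_N\bar b$. Then
$$c\not\perp_{N\bar a}\bar b\qquad\text{and}\qquad c\not\perp_{N\bar b}\bar a.$$

Choose $\Delta_1,\Delta_2$ witnessing these dependences as in (F6), and put
$$\rho(Z)=R_{\Delta_1}(c/NZ)+R_{\Delta_2}(c/NZ).$$
Take an inclusion-minimal set $Z$ of entries of $\bar a\bar b$ with $\rho(Z)=\rho(\bar a\bar b)$. It is disjoint from $N$ and contained in neither $\bar a$ nor $\bar b$. After shrinking the tuples, we may assume that they are nonempty and disjoint and that $\bar a\bar b$ lists $Z$ without repetition.

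By (F6), there is a formula $\theta(z;\bar w)$ over $N$, true of $(c;\bar a\bar b)$, all of whose instances have $R_{\Delta_l}$-rank at most $R_{\Delta_l}(c/NZ)$ for $l=1,2$.

Given $t$, take copies $\bar a_1,\dots,\bar a_t$ of $\bar a$ and $\bar b_1,\dots,\bar b_t$ of $\bar b$ over $N$, jointly independent over $N$. Let $U$ be the set of all their entries and $Z_{ij}$ the set of entries of $\bar a_i\bar b_j$. By (F2) and extension, choose $c_{ij}$ with
$$c_{ij}\bar a_i\bar b_j\equiv_N c\bar a\bar b,\qquad c_{ij}\perp_{NZ_{ij}}U.$$
Then $(U\setminus Z_{ij})\perp_N c_{ij}Z_{ij}$.

Suppose that $\theta(c_{ij};\bar w)$ holds for a tuple $\bar w$ from $U$. By (F3), the entries of $\bar w$ outside $Z_{ij}$ can be replaced by elements of $N$ while keeping $\theta$ true. So both ranks of $c_{ij}$ over $N\cup(\bar w\cap Z_{ij})$ are as small as over $NZ_{ij}$. Minimality of $Z$ gives $Z_{ij}\subseteq\bar w$, and hence $\bar w$ enumerates $Z_{ij}$.

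Let $W=\{c_{ij}:i\le j\}$. Let $\chi(x,y)$ say that $\theta(z;\bar w)$ holds for some $z\in W$ and some tuple $\bar w$ from $U$ containing $x$ and $y$. If $a_i,b_j$ are the first entries of $\bar a_i,\bar b_j$, then $\chi(a_i,b_j)$ holds exactly when $i\le j$.

The formula $\chi$ does not depend on $t$, and its parameters can be marked by unary predicates. Since $U$ and $W$ are finite, the existence of this configuration is expressed by an $L$-sentence. It therefore occurs in a member of $\mathcal C$ for every $t$, contradicting monadic stability. ∎

**Lemma 2.**

(a) *Indivisibility is invariant under automorphisms and passes from $X$ to every subset of $\operatorname{acl}(X)$.*

(b) *If $A\perp_C B$, the members of any small family of indivisible sets can be distributed between the two sides while preserving independence.*

(c) *If $X$ is indivisible, $A\perp_C B$ and $A\perp_C X$, then $A\perp_C BX$. Hence a set of points is independent from $A$ over $C$ if each of its members is.*

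(d) *A union of indivisible sets $X_1,\dots,X_n$ is divisible if and only if there are $i\neq j$ and $C$ with $X_i\perp_C X_j$ and neither set contained in $\operatorname{acl}(C)$.*

(e) *The relation $a\not\perp_C b$ is an equivalence relation on the points outside $\operatorname{acl}(C)$.*

(f) *If $a$ is a point and $D$ is closed, then $\operatorname{cb}(a/D)$ is indivisible.*

*Proof.* Part (a) follows from (F1). For (b), add the sets one at a time, using finite character at limit stages.

(c) The other alternative in the definition is $AX\perp_C B$. It gives $A\perp_{CX}B$, which together with $A\perp_C X$ yields the same conclusion.

(d) Given such $i,j,C$, the union cannot be added to either side of $X_i\perp_C X_j$, since that would make $X_i$ or $X_j$ independent from itself. Conversely, let $A\perp_C B$ witness divisibility, and distribute the $X_i$ by (b). Each side receives a set not contained in $\operatorname{acl}(C)$, since otherwise the whole union could be put on the other side.

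(e) Reflexivity and symmetry follow from (F1). If $a\perp_C b$, then any point can be added to one side, so it is independent from $a$ or from $b$. This is transitivity.

(f) Given $A\perp_C B$, distribute the members of a Morley sequence in $\operatorname{tp}(a/D)$. One side receives infinitely many of them. By (F4), its algebraic closure contains $\operatorname{cb}(a/D)$. ∎

The next two lemmas produce indivisible sets over which a desired independence holds.

**Lemma 3.** *Let $a$ be a point with $a\notin\operatorname{acl}(B)$. There is a closed set $C$ such that $a\notin C$, $a\perp_C B$, and $aC$ is indivisible.*

*Proof.* There is a closed $D\supseteq B$ with $a\notin D$ such that, for every $N$,
$$a\notin\operatorname{acl}(DN)\quad\Longrightarrow\quad a\perp_D N.\tag{2}$$
Otherwise we could keep taking nonalgebraic forking extensions, with unions at limit stages, contradicting local character.

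Put $C=\operatorname{cb}(a/D)$. Then $a\notin C$ and $a\perp_C B$, and $C$ is indivisible by Lemma 2(f).

Suppose that $aC$ is divisible. By Lemma 2(d) there is $N$ with
$$a\perp_N C,\qquad a\notin\operatorname{acl}(N),\qquad C\not\subseteq\operatorname{acl}(N).$$
Moving $N$ over $aC$, we may assume $N\perp_{aC}D$. Since $a\perp_C D$, we get $aN\perp_C D$. Hence $a\perp_{CN}D$, and so $a\perp_N D$. It follows that $a\notin\operatorname{acl}(DN)$, and (2) gives $a\perp_D N$. Now (1) gives $C\subseteq\operatorname{acl}(N)$, a contradiction. ∎

**Lemma 4.** *Let $D$ be closed and let $\bar b=(b_1,\dots,b_k)$ be points that are pairwise dependent over $D$. There is a closed indivisible $C\subseteq D$ with $\bar b\perp_C D$.*

*Proof.* Put $C_i=\operatorname{cb}(b_i/D)$ and $C=\operatorname{acl}(C_1\cdots C_k)$. Lemma 2(c) gives $\bar b\perp_C D$.

Suppose that $C$ is divisible. By Lemma 2(a,d,f), there are $i\ne j$ and $N$ with $C_i\perp_N C_j$ and neither set contained in $\operatorname{acl}(N)$. Moving $N$ over $D$, assume $N\perp_D\bar b$. By (1), we have $b_i\not\perp_N C_i$ and $b_j\not\perp_N C_j$. Distributing $b_i$ and $b_j$ must therefore give
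$$b_iC_i\perp_N b_jC_j.$$

Put $N'=NC_iC_j$. Then $b_i\perp_{N'}b_j$. Also $b_i\perp_{N'}D$, because $b_i\perp_{C_i}DN$. Lemma 2(c) gives $b_i\perp_{N'}Db_j$, so $b_i\perp_{DN}b_j$. Together with $b_i\perp_D N$, this gives $b_i\perp_D b_j$, a contradiction. ∎

## 4. Sliding and connectivity

Let $\Gamma$ be the graph whose vertices are the points, with distinct $a,b$ adjacent when $\{a,b\}$ is indivisible. The next lemma moves a point along $\Gamma$ until it is algebraic over a given set $B$. It carries a definable set along without changing that set's trace on $B$.

**Lemma 5 (Sliding).** *Let $a$ be a point, $\varphi(x;y)$ a formula without parameters, and $B$ a set. Here $y$ may be a tuple. There are points $a=a_0,\dots,a_m$, formulas $\varphi=\varphi_0,\dots,\varphi_m$ without parameters, and closed sets $C_0,\dots,C_{m-1}$ with the following properties, where $X_i=\varphi_i(a_i;\mathbb U)$.*

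1. *We have $a_m\in\operatorname{acl}(B)$, and every $X_i$ belongs to $S_\varphi$.*
2. *For $i<m$, the set $a_iC_i$ is indivisible, $a_{i+1}\in C_i$, and $a_i\perp_{C_i}B$.*
3. *For $i<m$, if $a'\equiv_{C_i}a_i$ and $a'\perp_{C_i}b$, then $\varphi_i(a';b)\iff\varphi_{i+1}(a_{i+1};b)$.*

*In particular, $a_0,\dots,a_m$ is a walk in $\Gamma$, and all the $X_i$ contain the same tuples from $B$.*

*Proof.* Suppose that $a_i$ and $\varphi_i$ have been constructed. If $a_i\in\operatorname{acl}(B)$, stop. Otherwise take $C_i$ from Lemma 3. Let $p$ be the global nonforking extension of $\operatorname{tp}(a_i/C_i)$, and put
$$X_{i+1}=\{b:\varphi_i(x;b)\in p\}.$$
This set is $C_i$-definable by (F5). Let $a_{i+1}\in C_i$ be its canonical parameter, and choose $\varphi_{i+1}$ with $X_{i+1}=\varphi_{i+1}(a_{i+1};\mathbb U)$. Since $C_i$ is indivisible, $a_{i+1}$ is a point. Properties 2 and 3 hold by construction.

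Let $(a^j)$ be a Morley sequence in $\operatorname{tp}(a_i/C_i)$. The sets $\varphi_i(a^j;\mathbb U)$ are images of $X_i$ under automorphisms, and they converge to $X_{i+1}$. As $S_\varphi$ is topologically closed and invariant under automorphisms, $X_{i+1}\in S_\varphi$.

It remains to prove termination. The $a^j$ are distinct because $a_i\notin C_i$. For $i\ge1$, the element $a_i$ is a canonical parameter of $X_i$, so the sets $\varphi_i(a^j;\mathbb U)$ are also distinct. They all have the same Cantor–Bendixson rank in $S_\varphi$ as $X_i$. Their limit $X_{i+1}$ therefore has strictly greater rank. By (F5), the process stops. ∎

We now show that forking is connectivity in $\Gamma$. Related descriptions are known for nowhere dense graphs [I] and, in terms of flips, for monadically stable structures [PT].

**Proposition 6.** *Let $D$ be closed and indivisible, and let $a,b$ be points. Then $a\not\perp_D b$ if and only if $a$ and $b$ lie in the same component of $\Gamma-D$.*

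*Proof.* Adjacent points outside $D$ are dependent over $D$ by Lemma 2(d). Lemma 2(e) then gives the "if" direction.

Suppose that $a\not\perp_D b$. We slide first $a$ and then $b$.

*Sliding $a$.* Choose $\varphi(x;y,z)$, $d\in D$ and $b^1,\dots,b^k$ as in the dividing clause of (F1). Apply Lemma 5 to $a$ and $\varphi$ with $B=Db$. Every $X_i$ contains $(b,d)$. Since $X_i\in S_\varphi$, it omits some $(b^j,d)$. Thus $X_i$ is not $D$-definable, and so $a_i\notin D$. We have joined $a$ in $\Gamma-D$ to a point
$$a'\in\operatorname{acl}(Db)\setminus D.$$

*Sliding $b$.* Choose $d'\in D$, an integer $\ell$, and a formula $\theta(y;x,z)$ true of $(b;a',d')$ that has at most $\ell$ solutions $x$ for each $y,z$. Apply Lemma 5 to $b$ and $\theta$ with $B=Da'$, obtaining points $b_i$ and sets $Y_i$. Every $Y_i$ contains $(a',d')$. Since $Y_i\in S_\theta$, it contains at most $\ell$ pairs with second entry $d'$. Hence $a'\in\operatorname{acl}(Db_i)$, and in particular $b_i\notin D$. We have joined $b$ in $\Gamma-D$ to a point $b'$ with
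$$b'\in\operatorname{acl}(Da'),\qquad a'\in\operatorname{acl}(Db').$$

It remains to show that $\{a',b'\}$ is indivisible. Otherwise, $a'\perp_N b'$ for some $N$ over which neither is algebraic. As $D$ is indivisible, $a'D\perp_N b'$ or $a'\perp_N b'D$. The first gives $b'\perp_N b'$ and the second gives $a'\perp_N a'$. Both are impossible. ∎

## 5. Indivisible tuples determine all types

**Proposition 7.** *Let $\sigma$ be a permutation of the points such that $\sigma$ and $\sigma^{-1}$ preserve the type of every finite indivisible tuple. Then $\sigma$ preserves the type of every finite tuple of points.*

*Proof.* The hypothesis makes $\sigma$ an automorphism of $\Gamma$. On each small indivisible set, $\sigma$ is elementary and so agrees with an automorphism of $\mathbb U^{\rm eq}$. In particular, if $C$ is closed and indivisible, then so is $\sigma C$. For such $C$ and tuples of points $\bar b,\bar c$, Proposition 6 and Lemma 2(c) give
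$$\bar b\perp_C\bar c\quad\Longrightarrow\quad\sigma\bar b\perp_{\sigma C}\sigma\bar c.\tag{3}$$

A *violation* is a formula $\varphi(x_1,\dots,x_k)$ without parameters, together with a tuple $\bar a$ of points, such that $\varphi(\bar a)$ holds and $\varphi(\sigma\bar a)$ fails. Suppose that one exists, and take $k$ minimal. Conjoining $\varphi$ with any formula true of $\bar a$ gives another violation.

Say that $\varphi$ is *algebraic in $x_j$* if there is a uniform finite bound on the number of solutions $x_j$ when the other variables are fixed.

**Step 1. There is a violation of length $k$ whose formula is algebraic in every variable.**

We treat the variables one at a time. Write the current violation as $\varphi(a;\bar b)$, with $a$ in the position being treated. Apply Lemma 5 with $B=\bar b$.

We claim that every $\varphi_i(a_i;\bar b)$ is a violation. All these formulas hold, because the $X_i$ agree on $B$. For $i<m$, let $\tau$ be an automorphism agreeing with $\sigma$ on the indivisible set $a_iC_i$. By (3), $\sigma a_i\perp_{\sigma C_i}\sigma\bar b$, so $a_i\perp_{C_i}\tau^{-1}\sigma\bar b$. Apply Lemma 5(3) and then $\tau$. Since $a_{i+1}\in C_i$, this gives
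$$\varphi_i(\sigma a_i;\sigma\bar b)\iff\varphi_{i+1}(\sigma a_{i+1};\sigma\bar b).$$
The claim follows by induction.

As $a_m\in\operatorname{acl}(\bar b)$, we can conjoin $\varphi_m$ with a formula that is true of $(a_m,\bar b)$ and algebraic in the treated variable.

We must also retain algebraicity in the variables treated earlier. Suppose that $\varphi$ was algebraic in such a variable $x_l$, with bound $\ell$. Then every set in $S_\varphi$ contains at most $\ell$ tuples with any prescribed entries outside position $l$. In particular, this holds for $X_m$. It is a first-order property of $a_m$, and we conjoin that property as well. This completes Step 1.

**Step 2. No such violation exists.**

Each entry of $\bar a$ is now algebraic over the remaining entries. Also, $\bar a$ is divisible, since $\sigma$ changes its type. By Lemma 2(d), there is a closed $D$ such that two entries of $\bar a$ lie outside $D$ and are independent over $D$.

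Let $\bar b$ be the subtuple formed by the dependence class over $D$ of one of these entries, and let $\bar c$ be the rest of $\bar a$. By Lemma 2(c,e), $\bar b\perp_D\bar c$.

Both subtuples have an entry outside $D$. Neither has length one, for that entry would be algebraic over the other subtuple and independent from it over $D$, and hence would lie in $D$. So both have length at most $k-2$.

By Lemma 4, there is a closed indivisible $C\subseteq D$ with $\bar b\perp_C D$. Hence $\bar b\perp_C\bar c$. After composing $\sigma$ with an automorphism, which does not change its violations, we may assume that $\sigma$ fixes $C$ pointwise.

Every $e\in C$ is a point. By minimality of $k$, the map $\sigma$ preserves the types of $(\bar b,e)$ and $(\bar c,e)$. Every finite tuple from $C$ has a code in $C$, so
$$\sigma\bar b\equiv_C\bar b,\qquad\sigma\bar c\equiv_C\bar c.$$
By (3), $\sigma\bar b\perp_C\sigma\bar c$. Stationarity gives $\sigma\bar a\equiv_C\bar a$, a contradiction. ∎

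## 6. The sparse structure

We now work uniformly in all models of $T_0$. An imaginary sort is given by a formula defining an equivalence relation on $n$-tuples. We may assume that it does so in every structure, by replacing it with equality wherever it fails to. Write $\pi$ for the quotient map.

Let $Y$ be a subset of an imaginary sort, defined without parameters. A **$t$-grid in $Y$** consists of a partition of the $n$ coordinates into two blocks, and tuples $\bar u_1,\dots,\bar u_t$ and $\bar v_1,\dots,\bar v_t$ for these blocks, such that the elements $\pi(\bar u_i,\bar v_j)$ are $t^2$ distinct members of $Y$.

Call $Y$ a **point sort** if, for some $t$, it has no $t$-grid in any model of $T_0$. The real universe $V$ is a point sort, since it has no $2$-grid.

**Lemma 8.** *In any monster model of $T_0$, an imaginary is a point if and only if it belongs to a point sort.*

*Proof.* Suppose that $e$ is not a point, as witnessed by $A\perp_C B$ with $C$ closed. By Lemmas 1 and 2(b), we can distribute the coordinates of a representative of $e$. This gives $e=\pi(\bar u,\bar v)$ with $A\bar u\perp_C B\bar v$. Since $e$ can be added to neither side,
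$$e\notin\operatorname{acl}(C\bar u)\cup\operatorname{acl}(C\bar v).$$
Take copies $\bar u_i,\bar v_j$ of $\bar u,\bar v$ over $C$, for $i,j<\omega$, jointly independent over $C$. Put $e_{ij}=\pi(\bar u_i,\bar v_j)$. By stationarity, $\bar u_i\bar v_je_{ij}\equiv_C\bar u\bar ve$.

If $e_{ij}=e_{i'j'}$ with $i\ne i'$, then $\bar u_i\perp_{C\bar v_j}\bar u_{i'}\bar v_{j'}$ forces $e_{ij}\in\operatorname{acl}(C\bar v_j)$, which is false. The case $j\ne j'$ is symmetric. Thus every $\emptyset$-definable set containing $e$ has arbitrarily large grids.

Conversely, suppose that $e$ lies in no point sort. Then every $\emptyset$-definable $Y\ni e$ has $t$-grids for all $t$. Otherwise the formula "$x\in Y$ and $Y$ has no $t$-grid" would define a point sort containing $e$.

There are only finitely many partitions of the coordinates. Compactness and Ramsey's theorem therefore give mutually indiscernible sequences $(\bar u_i)$ and $(\bar v_j)$, indexed by $\omega+\omega$, such that the $\pi(\bar u_i,\bar v_j)$ are distinct realisations of $\operatorname{tp}(e)$.

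Let $C$ consist of the tuples with finite indices. Then $\bar u_\omega\perp_C\bar v_\omega$ by (F3). The element $e'=\pi(\bar u_\omega,\bar v_\omega)$ has infinitely many conjugates over each of $C\bar u_\omega$ and $C\bar v_\omega$. If it could be added to one side of this independence, it would be algebraic over that side together with $C$. So $e'$ is not a point, and neither is $e$. ∎

For $M\models T_0$, define a many-sorted structure $M^*$ as follows.

- Its sorts are disjoint copies of the sets $Y(M)$, for all point sorts $Y$.
- It has a binary relation for each formula without parameters that defines, in every model of $T_0$, a partial function from one point sort to another.

Call its language $L^*$. A formula defining a partial function in one model can be made to do so in all models, by conjoining the sentence that says so. Partial identity functions express all $\emptyset$-definable subsets of point sorts. In particular, they express the truth of every $L$-sentence.

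**Proposition 9.** *Let $\varphi$ be an $L^{\rm eq}$-formula without parameters whose free variables range over point sorts. There is a single $L^*$-formula that, for every $M\models T_0$, defines in $M^*$ the same relation as $\varphi$.*

*Proof.* By compactness, it suffices to show that two tuples with the same $L^*$-type agree on $\varphi$, even if they come from different models of $T_0$. Those models are elementarily equivalent, since $L^*$ expresses all $L$-sentences. So we may place both tuples in one monster model $\mathbb U$.

We choose $\mathbb U$ so that $\mathbb U^*$ is also strongly homogeneous. A sufficiently large special model has this property [H, §10.4]. If $\mathbb U$ is finite, all sorts are finite and the property is automatic. Thus some automorphism $\sigma$ of $\mathbb U^*$ sends the first tuple to the second.

The map $\sigma$ preserves the partial identity functions between overlapping point sorts. By Lemma 8, it therefore induces a well-defined permutation of the points. It preserves the type of each single point, because it preserves all $\emptyset$-definable subsets of point sorts.

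Let $\bar a$ be a finite indivisible tuple. Its code $e$ is a point by Lemma 2(a), and $a_i=f_i(e)$ for functions $f_i$ of $L^*$. Hence $\sigma a_i=f_i(\sigma e)$. As $\sigma e$ has the same type as $e$, the tuple $\sigma\bar a$ has the same type as $\bar a$. The same holds for $\sigma^{-1}$. Proposition 7 now shows that $\sigma$ preserves $\varphi$. ∎

Let $F$ be a finite sublanguage of $L^*$ containing the sort $V$. Define a coloured graph $H_F(M)$ as follows. Its *main vertices* are the elements of the sorts in $F$, coloured by their sorts. For each function $f\in F$ and each $u$ in its domain, add a path
$$u\;-\;u'\;-\;u''\;-\;f(u),$$
where $u'$ and $u''$ are new vertices with colours $(f,1)$ and $(f,2)$. If $u$ and $f(u)$ are the same vertex, this is a triangle. The $F$-reduct of $M^*$ is uniformly definable in $H_F(M)$.

**Proposition 10.** *For every finite $F$, the class $\{H_F(M):M\in\mathcal C\}$ is nowhere dense.*

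*Proof.* Suppose that these graphs contain subdivisions of arbitrarily large cliques with paths of length at most $r$. The new vertices have degree two, so the branch vertices $v_i$ are main vertices. For $i<j$, list the main vertices on the path from $v_i$ to $v_j$:
$$v_i=e^0_{ij},\ e^1_{ij},\ \dots,\ e^s_{ij}=v_j.$$
Consecutive ones are related by a function in $F$, in one direction or the other. By Ramsey's theorem, we may assume that $s$, the sorts, the functions and their directions do not depend on $i,j$.

By compactness and Ramsey's theorem, some monster model of $T_0$ contains such a configuration indexed by $\omega+\omega$ that is order-indiscernible. That is, the type of a finite subconfiguration depends only on the order of its indices. All its members are points, by Lemma 8.

Let $C$ consist of the members whose indices are all finite. The type $\operatorname{tp}(v_\omega/Cv_{\omega+1})$ is finitely satisfied by the $v_i$ with $i<\omega$. So (F3) gives
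$$v_\omega\perp_C v_{\omega+1}.$$

No $e^l_{\omega,\omega+1}$ is algebraic over $C$, since the elements $e^l_{\omega+2q,\,\omega+2q+1}$, for $q<\omega$, are distinct conjugates of it. Of two consecutive elements on this path, one is definable from the other, so they are dependent over $C$. Lemma 2(e) now gives $v_\omega\not\perp_C v_{\omega+1}$, a contradiction. ∎

**Proof of Theorem A.** Apply Proposition 9 to each relation of $L$. Let $F$ be a finite sublanguage containing $V$ and all sorts and symbols used in the resulting formulas. Set $H(M)=H_F(M)$.

Part 1 is Proposition 10, and part 2 follows from the choice of $F$. The definability in part 3 holds by construction, and fixed formulas can be evaluated in polynomial time. The isomorphism statement follows because each of $M$ and $H(M)$ is defined from the other without parameters.

For part 4, we use the following theorem of Pilipczuk, Siebertz and Toruńczyk [PST]. Fix a nowhere dense class, a formula $\psi(x;\bar y)$ with $x$ a single variable, and $\varepsilon>0$. Then in each graph of the class, the vertices realise $O(|A|^{1+\varepsilon})$ different $\psi$-types over any nonempty vertex set $A$. This also applies to coloured graphs, since colours can be encoded by pendant leaves.

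Let $Y\in F$ be a sort with quotient map $\pi$. By Proposition 9, the relation "$x\in Y$ and $x=\pi(\bar y)$" is uniformly definable in $H_{F'}(M)$ for some finite $F'\supseteq F$. These graphs form a nowhere dense class by Proposition 10. Distinct elements of $Y(M)$ have distinct types for this formula over the universe of $M$. Hence $|Y(M)|=O(|M|^{1+\varepsilon})$. Finally, the size of $H_F(M)$ is linear in its number of main vertices. ∎

**Proof of Corollary D.** Compute $H(M)$. Translate the query using Theorem A(2), restricting its variables to the colour $V$. Now apply the algorithms for nowhere dense classes. For a fixed formula on $N$-vertex graphs, these decide truth [GKS] and count solutions [GS] in time $O(N^{1+\varepsilon})$, and enumerate solutions with constant delay after that much preprocessing [SSV]. Theorem A(4) gives the stated bounds after rescaling $\varepsilon$. ∎

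## 7. Existential positive sparsification

**Proof of Theorem C.** The "if" direction is proved in [MS]. For the converse, let $\mathcal C$ be a monadically stable, co-matching-free class of reflexive graphs, with edge relation $E$.

There is a bound on the length of patterns $E(c_i,d_j)\iff i\ne j$ in models of $T_0$, even when the vertices are not required to be distinct. Indeed, the $c_i$ are automatically distinct, as are the $d_i$, and reflexivity gives $c_i\ne d_i$. Each pair $\{c_i,d_i\}$ thus meets at most two others. So a long pattern contains a long pattern on distinct vertices.

**Claim.** *When Lemma 5 is applied to $\varphi=E$, we have $X_{i+1}\subseteq X_i$ for all $i<m$.*

Suppose that $b\in X_{i+1}\setminus X_i$. Choose a Morley sequence $a^0=a_i,a^1,a^2,\dots$ over $C_i$ with $(a^j)_{j\ge1}\perp_{C_i}a_ib$. By Lemma 5(3), $\varphi_i(a^j;b)$ holds exactly when $j\ne0$. The sequence is an indiscernible set, so for each $l$ there is $b^l$ with
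$$\varphi_i(a^j;b^l)\iff j\ne l.$$
Each set $\varphi_i(a^j;\mathbb U)$ lies in $S_E$, and so agrees on $\{b^1,\dots,b^t\}$ with the neighbourhood of a vertex. This gives a forbidden pattern of every length $t$, proving the claim.

Now let $ab$ be an edge in a monster model of $T_0$. Apply Lemma 5 to $a$ and $E$ with $B=\{b\}$, and put $a_{m+1}=b$. Each pair $(a_i,a_{i+1})$ is indivisible; for $i=m$ this holds because $a_m\in\operatorname{acl}(b)$. By the claim, these pairs satisfy the formulas
$$\eta_i(x_i,x_{i+1}):=\forall y\,\bigl(\varphi_{i+1}(x_{i+1};y)\to\varphi_i(x_i;y)\bigr)\qquad(i<m),$$
$$\eta_m(x_m,x_{m+1}):=\varphi_m(x_m;x_{m+1}).$$
The conjunction of the $\eta_i$ logically implies $E(x_0,x_{m+1})$.

By Lemma 8, choose point sorts $P_i\ni a_i$, with $P_0=P_{m+1}=V$, and point sorts $Q_i$ containing the codes of the pairs $(a_i,a_{i+1})$. Shrink $Q_i$ so that, in every model, it consists only of codes of pairs in $P_i\times P_{i+1}$ satisfying $\eta_i$. Let $f_i,g_i$ be its two projections. The formula
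$$\exists x_1\dots x_m\ \exists e_0\dots e_m\ \bigwedge_{i=0}^m\bigl(f_i(e_i)=x_i\ \wedge\ g_i(e_i)=x_{i+1}\bigr)$$
holds of $(a,b)$, and it implies $E(x_0,x_{m+1})$ in every model of $T_0$.

Thus every edge in every model of $T_0$ satisfies a formula of this kind. By compactness, $E$ is equivalent to a finite disjunction of them. Let $F$ be a finite sublanguage containing their sorts and symbols, and add a loop at every vertex of $H_F(M)$. The resulting class is nowhere dense by Proposition 10.

In these graphs, $f(u)=v$ holds exactly when $u$ and $v$ have the correct sort colours and are joined by a walk $u,u',u'',v$ whose inner vertices have colours $(f,1)$ and $(f,2)$. This condition is existential positive, and the loops do not affect it. So $E$ has a uniform existential positive definition on the colour class $V$. ∎

## 8. Remaining questions

The proof uses compactness and gives no explicit bound on the formulas defining $H(M)$. In particular, the exponent of the preprocessing time depends on $\mathcal C$. It would be useful to have an absolute exponent.

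The vertices of $H(M)$ are classes of tuples, and we do not claim that $H(M)$ is a transduction of $M$. Our results therefore leave open the refinements in [MS] that ask the sparse class to inherit every transduction-closed property of $\mathcal C$.

## References

- **[AA]** H. Adler, I. Adler. Interpreting nowhere dense graph classes as a classical notion of model theory. *European J. Combin.* 36 (2014).
- **[BS]** J. Baldwin, S. Shelah. Second-order quantifiers and the complexity of theories. *Notre Dame J. Formal Logic* 26 (1985).
- **[BL]** S. Braunfeld, M. C. Laskowski. Characterizations of monadic NIP. *Trans. Amer. Math. Soc. Ser. B* 8 (2021).
- **[BNOS]** S. Braunfeld, J. Nešetřil, P. Ossona de Mendez, S. Siebertz. Decomposition horizons and a characterization of stable hereditary classes of graphs. *European J. Combin.* (2025), 104130.
- **[D+]** J. Dreier, I. Eleftheriadis, N. Mählmann, R. McCarty, M. Pilipczuk, S. Toruńczyk. First-order model checking on monadically stable graph classes. FOCS 2024.
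- **[DGP]** J. Dreier, J. Gajarský, M. Pilipczuk. Efficient reversal of transductions of sparse graph classes. arXiv:2601.14906.
- **[DMST]** J. Dreier, N. Mählmann, S. Siebertz, S. Toruńczyk. Indiscernibles and flatness in monadically stable and monadically NIP classes. ICALP 2023.
- **[DMT]** J. Dreier, N. Mählmann, S. Toruńczyk. First-order model checking on monadically dependent graph classes. arXiv:2611.08143.
- **[GHNOO]** R. Ganian, P. Hliněný, J. Nešetřil, J. Obdržálek, P. Ossona de Mendez. Shrub-depth: capturing height of dense graphs. *Log. Methods Comput. Sci.* 15 (2019).
- **[GKS]** M. Grohe, S. Kreutzer, S. Siebertz. Deciding first-order properties of nowhere dense graphs. *J. ACM* 64 (2017).
- **[GPT]** J. Gajarský, M. Pilipczuk, S. Toruńczyk. Stable graphs of bounded twin-width. LICS 2022.
- **[GS]** M. Grohe, N. Schweikardt. First-order query evaluation with cardinality conditions. PODS 2018.
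- **[H]** W. Hodges. *Model Theory*. Cambridge University Press, 1993.
- **[I]** A. Ivanov. The structure of superflat graphs. *Fund. Math.* 143 (1993).
- **[KT]** S. Kreutzer, S. Tazari. Directed nowhere dense classes of graphs. arXiv:1104.3808.
- **[MS]** N. Mählmann, S. Siebertz. Existential positive transductions of sparse graphs. LICS 2026; arXiv:2601.15890.
- **[NOPRS]** J. Nešetřil, P. Ossona de Mendez, M. Pilipczuk, R. Rabinovich, S. Siebertz. Rankwidth meets stability. SODA 2021.
- **[NORS]** J. Nešetřil, P. Ossona de Mendez, R. Rabinovich, S. Siebertz. Linear rankwidth meets stability. SODA 2020.
- **[O]** P. Ossona de Mendez. First-order transductions of graphs. STACS 2021.
- **[P]** A. Pillay. *Geometric Stability Theory*. Oxford University Press, 1996.
- **[PST]** M. Pilipczuk, S. Siebertz, S. Toruńczyk. On the number of types in sparse graphs. LICS 2018.
- **[PT]** W. Przybyszewski, S. Toruńczyk. Flipping and forking. arXiv:2505.16745.
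- **[PZ]** K.-P. Podewski, M. Ziegler. Stable graphs. *Fund. Math.* 100 (1978).
- **[Sh]** S. Shelah. *Classification Theory*, 2nd ed. North-Holland, 1990.
- **[Si]** P. Simon. A note on stability and NIP in one variable. arXiv:2103.15799.
- **[SSV]** N. Schweikardt, L. Segoufin, A. Vigny. Enumeration for FO queries over nowhere dense graphs. *J. ACM* 69 (2022).
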